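\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\Ham}{\mathit{Ham}}
\newcommand{\tHam}{\widetilde{\mathit{Ham}}}
\newcommand{\cl}{\mathit{cl}}
\newcommand{\str}{\operatorname{str}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Commutator length of Hamiltonian diffeomorphisms\\
and the characteristic of the ground field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A perfect group has infinite commutator length if no fixed number of
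commutators suffices to write all of its elements. Entov proved this
for the universal cover of the Hamiltonian group $\Ham(M,\omega)$ of a
closed strongly semi-positive symplectic manifold whose quantum Euler
class is not nilpotent.

Under the same hypothesis we prove it for $\Ham(M,\omega)$ itself. If
$\dim M\geq 4$, this group carries infinitely many linearly independent
Hofer-Lipschitz homogeneous quasimorphisms. We deduce that
$\Ham(M,\omega)$ has infinite commutator length for every closed
symplectic four-manifold, except possibly the sphere bundles over the
torus. The main step is to show that spectral numbers over fields of
different characteristics always differ by unbounded amounts. This also
shows that the Hofer diameter is infinite for every closed strongly
semi-positive manifold of dimension at least four, and so for every
closed symplectic four-manifold.
\end{abstract}

\tableofcontents

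\section{An overview of the main results}

\subsection{Definitions and preliminaries}

Let $G$ be a perfect group. For $x\in G$, let $\cl(x)$ be the least
number of commutators with product $x$, and put $\cl(G)=\sup_x\cl(x)$.
A \emph{homogeneous quasimorphism} is a function $\mu:G\to\R$ such that
$\mu(x^k)=k\mu(x)$ for $k\in\Z$ and
$D=\sup|\mu(xy)-\mu(x)-\mu(y)|$ is finite. It satisfies
$|\mu(x)|\leq 2D\,\cl(x)$. Hence if $\mu(x)\neq0$, then $\cl(x^k)$ grows
linearly in $k$ and $\cl(G)=+\infty$.

Throughout, $(M^{2n},\omega)$ is a closed connected symplectic manifold.
A Hamiltonian $H:[0,1]\times M\to\R$ generates the flow $\varphi_H^t$ of
the vector field defined by $\omega(X_H,\cdot)=-dH_t$. The time-one maps
form the group $\Ham(M,\omega)$. This group and its universal cover
$\tHam(M,\omega)$ are perfect \cite{Ban}, and
$\cl(\Ham)\leq\cl(\tHam)$. The \emph{Hofer norm} of an element of
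$\Ham(M,\omega)$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$
over the Hamiltonians generating it.

Let $\Pi$ be the image of $\pi_2(M)$ in $H_2(M;\Z)/\mathit{Tors}$. The
manifold is \emph{strongly semi-positive} if no $A\in\Pi$ has both
$\omega(A)>0$ and $2-n\leq c_1(A)<0$. All four-manifolds and all
monotone manifolds have this property. The quantum cohomology of such a
manifold contains a canonical element $E$, the \emph{Euler class}, whose
definition is recalled in Section~\ref{sec-coeff}.

\subsection{The results}

M.~Entov \cite{En} proved that $\cl(\tHam(M,\omega))=+\infty$ if $M$ is
strongly semi-positive and $E$ is not nilpotent. We remove the universal
cover from this statement.

\begin{thm}\label{thm-main}
Let $(M,\omega)$ be strongly semi-positive, with $\dim M\geq4$, and
suppose that its Euler class is not nilpotent. Then $\Ham(M,\omega)$
carries infinitely many linearly independent homogeneous quasimorphisms,
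each $1$-Lipschitz in the Hofer metric. In particular,
\[
\cl(\Ham(M,\omega))=+\infty.
\]
\end{thm}

No information about $\pi_1(\Ham(M,\omega))$ is required.

\begin{exam}
The hypotheses hold for the following manifolds of dimension at least
four.

\noindent 1) Complex projective spaces and Grassmannians \cite{En}.

\noindent 2) All non-minimal symplectic four-manifolds
(Lemma~\ref{lem-blowup}).

\noindent 3) One-point blow-ups of manifolds with $c_1=0$. Here $c_1$ is
divisible by $n-1$, and the quantum cohomology has a field summand by a
result of D.~McDuff (see \cite{EP2}).
\end{exam}

For surfaces, $\cl(\Ham)=+\infty$ is due to J.-M.~Gambaudo and E.~Ghys
\cite{GG}. In dimension four, Theorem~\ref{thm-main} and earlier results
together give an almost complete answer.

\begin{thm}\label{thm-four}
Let $(M,\omega)$ be a closed symplectic four-manifold which is not an
$S^2$-bundle over the torus. Then $\Ham(M,\omega)$ carries a non-zero
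homogeneous quasimorphism, and $\cl(\Ham(M,\omega))=+\infty$.
\end{thm}

The method has one more consequence, which needs no assumption on the
Euler class.

\begin{thm}\label{thm-hofer}
Let $(M,\omega)$ be strongly semi-positive, with $\dim M\geq4$. Then
there is $\theta\in\Ham(M,\omega)$ such that the Hofer norm of
$\theta^k$ is at least $2|k|$ for all $k\in\Z$. In particular, the Hofer
diameter of $\Ham(M,\omega)$ is infinite for every closed symplectic
four-manifold.
\end{thm}

All three results are deduced in Section~\ref{sec-qm} from
Theorem~\ref{thm-sep}, which compares spectral numbers in different
characteristics.

\begin{rem}\label{rem-earlier}
1) E.~Shelukhin \cite{Sh} constructed a non-zero homogeneous
quasimorphism on $\tHam(M,\omega)$ for every closed $M$. It descends to
$\Ham(M,\omega)$ exactly when a certain homomorphism
$I_{c_1}:\pi_1(\Ham)\to\R$ vanishes. This already fails for the blow-up
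of $\C P^2$. A field summand of quantum cohomology also gives a
quasimorphism on $\tHam$ \cite{EP,Os,EP2,U-def}. It descends for
$\C P^n$ \cite{EP}, but not in general \cite{Os}; see \cite{McD} for a
study of this problem.

\smallskip\noindent
2) Infinite families of Floer-theoretic quasimorphisms were known for
particular manifolds, such as the monotone $S^2\times S^2$ \cite{FOOO}.
The work closest to ours concerns $\C P^n$. Y.~Kawamoto and E.~Shelukhin
\cite{KS} showed that spectral numbers there can depend on the ground
field by an unbounded amount. The recent preprint \cite{Ar} uses
$2$-adic valuations to construct an interval of linearly independent
Calabi quasimorphisms on $\Ham(\C P^n)$, $n\geq2$. Thus
Theorem~\ref{thm-main} is not new for $\C P^n$. The new point is that
dependence on the characteristic can be produced inside a Darboux ball,
for every prime, and then amplified on an arbitrary $M$.

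\smallskip\noindent
3) The Hofer diameter was known to be infinite for surfaces, for
symplectically aspherical manifolds, for $\C P^n$, and under various
conditions on quantum cohomology or on the Seidel representation; see
\cite{McD} and the references there. To our knowledge it was not known
for all four-manifolds, nor for all monotone manifolds.

\smallskip\noindent
4) One would like to know whether $\cl(\Ham(M,\omega))=+\infty$ for
\emph{every} closed symplectic manifold. We do not settle this. The
first case left open is $S^2\times T^2$, where $E=0$. Integral Floer
theory has now been constructed without semi-positivity \cite{BX}, but
we have not checked that it has all the properties used below, and we
make no claim in that generality.
\end{rem}

\section{Quasimorphisms and the ground field}\label{sec-qm}

In Sections~\ref{sec-coeff} and~\ref{sec-spec} we fix coefficients and
list the facts from Floer theory that we use. The key theorem is stated
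in Section~\ref{sec-key}. The rest of the section derives the results
above from it.

{\sl Throughout this section $(M,\omega)$ is strongly semi-positive.}

\subsection{Coefficients, quantum cohomology and the Euler class}
\label{sec-coeff}

Let $N_0$ be twice the order of the torsion subgroup of $H^*(M;\Z)$. The
letter $p$ always stands for $0$ or for a prime not dividing $N_0$. For
an integer $d\geq2$, the condition $p\nmid d$ includes the case $p=0$.

Let $R=\Z[1/N_0][\Pi]$ be the group ring, with monomials $e^A$, and let
$\K_p$ be the fraction field of $R/pR$. For an integral domain $R_1$ put
\[
\Lambda_{R_1}=\Big\{\sum r_iT^{\lambda_i}\ \Big|\ r_i\in R_1,\
\lambda_i\in\R,\ \lambda_i\to-\infty\Big\}.
\]
Counting spheres in the class $A$ with weight $e^AT^{-\omega(A)}$ defines
the quantum product on the free $\Lambda_R$-module $H^*(M;\Lambda_R)$
\cite{MS}. By change of coefficients we obtain the $\Z/2$-graded
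supercommutative algebras
\[
QH_p=H^*(M;\Lambda_{\K_p})
\]
over the complete valued fields $\Lambda_{\K_p}$. Let $\nu(\alpha)$ be
the largest exponent of $T$ occurring in $\alpha$. Then
$\nu(\alpha\alpha')\leq\nu(\alpha)+\nu(\alpha')$.

The pairing $\langle\alpha,\alpha'\rangle=\int_M\alpha\alpha'$ is
non-degenerate. If $\{\alpha_i\}$ is a homogeneous basis and
$\langle\alpha_i,\bar\alpha_j\rangle=\delta_{ij}$, the Euler class is
$E=\sum(-1)^{\deg\alpha_i}\alpha_i\bar\alpha_i\in H^*(M;\Lambda_R)$. It
satisfies
\begin{equation}\label{eq-str}
\langle E,\alpha\rangle=\str(\alpha),
\end{equation}
where $\str(\alpha)$ is the supertrace of multiplication by $\alpha$.
The Novikov ring of \cite{En} embeds in $\Lambda_{\K_0}$, so nilpotency
of $E$ has the same meaning here as there.

\subsection{Spectral numbers}\label{sec-spec}

We do not normalize Hamiltonians. Put $\hG=\tHam(M,\omega)\times\R$, and
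let $[H]\in\hG$ be the pair formed by the class of the flow of $H$ and
the mean value of $H$. Then
\[
[H][K]=[H_t+K_t\circ(\varphi_H^t)^{-1}],\qquad
[H]^{-1}=[-H_t\circ\varphi^t_H].
\]
The kernel of $\hG\to\Ham(M,\omega)$ is central. It contains the classes
$[s]$ of the constant Hamiltonians $s\in\R$.

The action of an orbit with a capping disc is $\int H\,dt$ minus the
area of the disc. For $0\neq\alpha\in QH_p$, the \emph{spectral number}
$c_p(\alpha,[H])$ is the infimum of the action levels of the Floer cycles
that represent the Piunikhin--Salamon--Schwarz (PSS) image of $\alpha$.
It is extended to degenerate $H$ by continuity. We write
$c_p(\phi)=c_p(1,\phi)$.

The following properties are standard. In the strongly semi-positive
case all curve counts are integers, and the proofs apply over any ground
field. See \cite[Chapter~12]{MS} and \cite{Oh,U-spec} for 1)--4),
\cite{EP,U-dual} for 5), and \cite{Se} and \cite[Section~12.5]{MS}
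for~6).

\begin{prop}\label{prop-spec}
Let $\phi,\psi\in\hG$.

\noindent 1) $c_p(\alpha,[0])=\nu(\alpha)$, and $c_p(\alpha,\cdot)$ is
invariant under conjugation.

\noindent 2) $c_p(\alpha,[H])-c_p(\alpha,[K])\leq
\int_0^1\max(H_t-K_t)\,dt$. In particular,
$c_p(\alpha,[s]\phi)=c_p(\alpha,\phi)+s$.

\noindent 3) $c_p(\alpha\alpha',\phi\psi)\leq
c_p(\alpha,\phi)+c_p(\alpha',\psi)$.

\noindent 4) If $H$ is supported in a displaceable open set, then
$c_p([H])$ is at most twice the displacement energy of that set.

\noindent 5) $c_p(\alpha,\phi)=-\inf c_p(\alpha',\phi^{-1})$, where the
infimum is over those $\alpha'$ for which the coefficient of $T^0$ in
$\langle\alpha,\alpha'\rangle$ is non-zero.

\noindent 6) Let $\gamma$ lie in the kernel of $\hG\to\Ham(M,\omega)$.
There are even classes $S,S'\in H^*(M;\Lambda_R)$, the Seidel elements of
$\gamma$ and $\gamma^{-1}$, such that $SS'=1$ and
$c_p(\alpha,\gamma\phi)=c_p(S_p\alpha,\phi)$ for every $p$. Here $S_p$
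is the image of $S$ in $QH_p$.
\end{prop}

Write $\phi\leq_p\psi$ if $c_p(\phi\psi^{-1})\leq0$. By 1)--3), this
relation is transitive and is preserved by left and right
multiplication. If $H\leq K$ pointwise, then $[H]\leq_p[K]$ for
every~$p$.

The next lemma is due to Entov and Polterovich \cite{EP,EP2}; see also
\cite{Os}. We recall the proof because our ground field differs from
theirs.

\begin{lem}\label{lem-EP}
Suppose that $e$ is an idempotent and that $L=eQH_p$ is a field. Then
$\bar c_p(e,\phi)=\lim_{k\to\infty}c_p(e,\phi^k)/k$ is a homogeneous
quasimorphism on $\hG$, and $\bar c_p(e,\phi)\leq c_p(\phi)$.
\end{lem}

\begin{proof}
All norms on a finite-dimensional space over a complete valued field are
equivalent. So $\nu|_L$ differs by a bounded amount from the unique
extension to $L$ of the valuation $\nu$ of $\Lambda_{\K_p}$. Take
$\alpha'$ as in 5), with $\alpha=e$. Then $\nu(e\alpha')\geq0$, and
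therefore the inverse $\alpha''$ of $e\alpha'$ in $L$ has
$\nu(\alpha'')\leq C$ for a fixed $C$. Since $e=\alpha'\alpha''$,
part 3) gives $c_p(e,\phi^{-1})\leq c_p(\alpha',\phi^{-1})+C$. Hence
$c_p(e,\phi)+c_p(e,\phi^{-1})\leq C$. A subadditive function with this
property is a quasimorphism. Finally,
$c_p(e,\phi^k)\leq\nu(e)+kc_p(\phi)$.
\end{proof}

\subsection{The key theorem}\label{sec-key}

\begin{thm}\label{thm-sep}
Let $(M,\omega)$ be strongly semi-positive, with $\dim M\geq4$, and let
$d\geq2$ be an integer. There is $\phi\in\hG$ such that
\[
c_p(\phi)\leq-1\ \text{ for all }p\nmid d,\qquad
c_p(\phi^{-1})\leq-1\ \text{ for all }p\mid d.
\]
\end{thm}

The proof takes up Sections~\ref{sec-minimax}--\ref{sec-proof}. We first
find a function on $\R^4$ whose minimax value detects whether $d$ is
invertible in the ground field. A sum of many copies of this function
controls the spectral numbers of a product of shears on a torus. We cut
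this product off and move it into a Darboux ball in $M$. A product of
conjugates of the resulting element, shifted by a constant, is the
required $\phi$.

\subsection{Proofs of Theorems~\ref{thm-main} and~\ref{thm-hofer}}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
\emph{Step 1: a quasimorphism in almost every characteristic.} Write the
characteristic polynomial of multiplication by $E$ on $H^*(M;\Lambda_R)$
as $t^lP(t)$, with $P(0)\neq0$. Since $E$ is not nilpotent,
$\deg P\geq1$. Let $\rho\in R$ be the coefficient of the highest power
of $T$ in $P(0)$, and put $R'=R[1/\rho]$. Then $P(0)$ is a unit of
$\Lambda_{R'}$, so $t^l$ and $P(t)$ generate the unit ideal of
$\Lambda_{R'}[t]$. Consequently there is an idempotent
$e\in H^*(M;\Lambda_{R'})$, a polynomial in $E$, such that
\[
P(E)e=0,\qquad E^l(1-e)=0.
\]
Let $\cP$ consist of $0$ and of the primes that divide neither $N_0$ nor
$\rho$. It contains all but finitely many primes. For $p\in\cP$ the map
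$R\to\K_p$ extends to $R'$. The algebra $eQH_p$ has dimension $\deg P$,
and $E$ acts invertibly on it.

This algebra is a product of fields (cf.\ \cite{Ab}). Indeed, let
$\alpha\in eQH_p$ be homogeneous and nilpotent. By \eqref{eq-str},
$\langle E\alpha,\alpha'\rangle=\str(\alpha\alpha')=0$ for all $\alpha'$.
So $E\alpha=0$, and $\alpha=0$. Odd elements have square zero, since
$p\neq2$. Thus $eQH_p$ is even, commutative and reduced. Let $L_j$ be
its field factors and $e_j$ their units, and put
\[
\mu_p=\frac1{\deg P}\sum_j[L_j:\Lambda_{\K_p}]\ \bar c_p(e_j,\cdot).
\]
This is a convex combination of the quasimorphisms of
Lemma~\ref{lem-EP}. Hence
\begin{equation}\label{eq-mu}
-c_p(\phi^{-1})\leq\mu_p(\phi)\leq c_p(\phi).
\end{equation}

\emph{Step 2: the differences descend.} Let $\gamma,S,S'$ be as in
Proposition~\ref{prop-spec}, part 6). Then
$\bar c_p(e_j,\gamma)=\lim\nu(S_p^ke_j)/k$ is the valuation of
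$S_pe_j\in L_j$. This equals the valuation of the field norm of
$S_pe_j$, divided by $[L_j:\Lambda_{\K_p}]$. Therefore
\[
\mu_p(\gamma)=\nu(\Delta_p)/\deg P,
\]
where $\Delta\in\Lambda_{R'}$ is the determinant of multiplication by
$eS+1-e$, and $\Delta_p$ is its image in $\Lambda_{\K_p}$. Since
$SS'=1$, the element $\Delta$ is a unit. Its leading coefficient is then
a unit of the domain $R'$, and so has non-zero image in $\K_p$. Thus
$\mu_p(\gamma)$ does not depend on $p\in\cP$.

A homogeneous quasimorphism is additive on commuting elements. It
follows that $\mu_p-\mu_0$ descends to $\Ham(M,\omega)$. By
Proposition~\ref{prop-spec}, part 2), each number
$\mu_p(\phi[H])-\mu_p(\phi)$ lies between $\int\min H_t\,dt$ and
$\int\max H_t\,dt$. So $\mu_p-\mu_0$ is $1$-Lipschitz in the Hofer
metric.

\emph{Step 3: independence.} It is enough to prove that the $\mu_p$,
$p\in\cP$, are linearly independent on $\hG$. Consider a non-trivial
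finite combination $\sum\lambda_p\mu_p$. If its non-zero coefficients
all have the same sign, it does not vanish on the constant $[1]$.
Otherwise, after changing the overall sign, we may assume that
$\lambda_0\leq0$. Let $d$ be the product of the primes with
$\lambda_p>0$, and take $\phi$ from Theorem~\ref{thm-sep}. By
\eqref{eq-mu},
$\sum\lambda_p\mu_p(\phi)\geq\sum|\lambda_p|>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hofer}]
Fix a prime $p\nmid N_0$, take $\phi$ from Theorem~\ref{thm-sep} with
$d=p$, and let $\theta$ be its image in $\Ham(M,\omega)$. Suppose that
$H$ generates $\theta^k$, $k\geq1$. Then $[H]=\gamma\phi^k$, with
$\gamma$ as in Proposition~\ref{prop-spec}, part 6). That proposition
gives
\begin{align*}
\textstyle\int\max H_t\,dt&\geq c_p(\gamma\phi^k)
\geq c_p(\gamma)-c_p(\phi^{-k})\geq\nu(S_p)+k,\\
\textstyle-\int\min H_t\,dt&\geq c_0(\gamma^{-1}\phi^{-k})
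\geq c_0(\gamma^{-1})-c_0(\phi^{k})\geq\nu(S'_0)+k.
\end{align*}
Reduction modulo $p$ can only delete terms, so
$\nu(S'_0)\geq\nu(S'_p)$. Also $\nu(S_p)+\nu(S'_p)\geq\nu(1)=0$. Adding
the two lines proves the theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-four}}

The following lemma is essentially known \cite{Bay,EP2,U-def}. We give
A.~Bayer's argument with our coefficients.

\begin{lem}\label{lem-blowup}
If a closed symplectic four-manifold contains an embedded symplectic
sphere of self-intersection $-1$, then its Euler class is not nilpotent.
\end{lem}

\begin{proof}
Let $C$ denote both the class of the sphere and its Poincar\'e dual. For
generic $J$ the class $C$ is represented by an embedded $J$-sphere. By
positivity of intersections, every class $A\neq C$ that contributes to
the quantum product has $A\cdot C\geq0$. Let
$\Lambda^+\subset\Lambda_R$ be the subring of series involving only
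monomials $e^A$ with $A\cdot C\geq0$. Let $I\subset\Lambda^+$ be the
ideal defined by $A\cdot C>0$.

Put $y=e^{-C}T^{\omega(C)}C$. Use a basis consisting of $1$, $y$, and
classes of positive degree orthogonal to $C$. The sphere in the class
$C$ contributes $e^CT^{-\omega(C)}C$ to the quantum square of $C$, and
nothing to products with classes orthogonal to $C$. By the divisor
axiom, every other non-zero class $A$ contributing to a product with $C$
has $A\cdot C\geq1$. It follows that multiplication by $y$ has its
matrix entries in $\Lambda^+$. Modulo $I$, it sends $1$ and $y$ to $y$,
and the other basis elements to zero. Its characteristic polynomial
$\chi$ is therefore congruent to $t^l(t-1)$ for some $l$.

If all roots of $\chi$ were multiple, the monic polynomial $\chi$ would
divide $(\chi')^2$ in $\Lambda^+[t]$. This is false modulo $I$. So, over
an algebraic closure of $\Lambda_{\K_0}$, multiplication by $y$ has a
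simple eigenvalue. The eigenspace is a one-dimensional direct factor of
the algebra, spanned by an idempotent $e$. By \eqref{eq-str},
$\langle E,e\rangle=1$. Hence $Ee$ is a non-zero multiple of $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-four}]
If $M$ is not minimal, apply Lemma~\ref{lem-blowup} and
Theorem~\ref{thm-main}. That theorem also covers $\C P^2$ and
$S^2\times S^2$, whose quantum cohomology is semisimple. Two cases
remain, and both follow from known results.

\emph{$M$ is ruled over a surface $\Sigma$ of genus at least two.} Let
$f$ be a homogeneous quasimorphism on $\pi_1(M)=\pi_1(\Sigma)$. Close up
the trajectories of a Hamiltonian isotopy by paths of bounded length,
apply $f$, integrate against $\omega^2$, and homogenize. The result is a
homogeneous quasimorphism $\Psi$ on $\Ham(M,\omega)$ \cite{Pol}. Choose
a pair of pants in $\Sigma$ whose oriented boundary curves
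$g_1,g_2,g_3$ are essential and pairwise non-isotopic. By \cite{EF} we
can choose $f$ with $\sum f(g_i)\neq0$. Let $H$ be the pull-back of a
function which equals $1$ on the pair of pants and decreases to $0$
across collars of its boundary. If $\vartheta_i\in\R/\Z$ is the angular
coordinate on the $i$-th collar, then
\[
\Psi(\varphi_H^1)=\sum_if(g_i)\int d\vartheta_i(X_H)\,\omega^2
=\pm2\,\omega(\text{fiber})\sum_if(g_i)\neq0.
\]

\emph{$M$ is minimal and neither rational nor ruled.} Let $\gamma$ be a
Hamiltonian loop, generated by a Hamiltonian of mean zero. Let
$X\to S^2$ be the associated fibration, with coupling class $u$ and
vertical Chern class $c$. By \cite{Sh} it suffices to show that
$I_{c_1}(\gamma)=\int_Xcu^2$ vanishes.

We use McDuff's theorem \cite{McD} that for such $M$ the quantum product
is undeformed and the asymptotic spectral number of every such loop is
zero. The Seidel element is a multiple of the unit plus a nilpotent
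class. So the theorem says that the multiple
$\sum_\sigma n_\sigma T^{-u(\sigma)}$ has leading exponent $0$. Here
$n_\sigma$ counts the sections in the class $\sigma$ through a point,
and $n_\sigma\neq0$ implies $c(\sigma)=0$ for dimensional reasons.

Add to the coupling form a small multiple $t$ of a closed form
representing $c$. The fiber is still minimal and neither rational nor
ruled, and the numbers $n_\sigma$ do not change. The new coupling class
is $u+tc-\kappa(t)\,\mathrm{PD}[\text{fiber}]$ for some number
$\kappa(t)$. All the exponents are thus shifted by $\kappa(t)$, and
McDuff's theorem gives $\kappa(t)=0$. The cube of a coupling class
vanishes. So $\int_X(u+tc)^3=0$ for all small $t$, and
$\int_Xcu^2=0$.
\end{proof}

\section{Minimax values which depend on the characteristic}
\label{sec-minimax}

We now begin the proof of Theorem~\ref{thm-sep}. This section is
finite-dimensional topology.

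{\sl Homology is taken over the prime field of characteristic $p$.}

\subsection{Minimax values of sums}

Let $Q$ be a non-degenerate quadratic form of index $\iota$ on a vector
space $\cE$. Let $\Phi=Q+f$, where $f$ is smooth and both $f$ and $df$
are bounded. Put $\cE^-=\{Q<-C\}$, with $C$ large. The homology of
$(\cE,\cE^-)$ is one-dimensional and lies in degree $\iota$. Let
$\ell_p(\Phi)$ be the infimum of those $t$ for which the generator is
represented in $\{\Phi<t\}$. Then $\inf f\leq\ell_p(\Phi)\leq\sup f$,
and $\ell_p(-\Phi)=-\ell_p(\Phi)$ by duality \cite{Vi}.

For a function $S=Q+f$ of the same kind on $N\times\cE$, with $N$
closed, connected and oriented, define $\ell_p([N];S)$ in the same way,
using the product of $[N]$ with the generator. Suppose that $S\leq S'$
and that the two quadratic parts have a common maximal negative definite
subspace. Then $\ell_p([N];S)\leq\ell_p([N];S')$, because a large disc
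in that subspace represents both generators.

The next lemma is a form of C.~Viterbo's inverse reduction inequality
\cite{Vi-red}. What matters is that the bound does not depend on $m$.

\begin{lem}\label{lem-sum}
Let $\Phi_i=Q_i+f_i$ be such functions on $N\times\cE_i$, $1\leq i\leq
m$, with $\sup f_i-\inf f_i\leq D$. Let $g\in C^\infty(N)$ satisfy
$\sum_i\ell_p(\Phi_i(z,\cdot))\leq g(z)$ for all $z\in N$. Then the
function $S=\sum_i\Phi_i(z,\xi_i)-g(z)$ on $N\times\prod\cE_i$ satisfies
\[
\ell_p([N];S)\leq D\dim N.
\]
\end{lem}

\begin{proof}
Put $\cE=\prod\cE_i$ and $S_z=S(z,\cdot)$, and fix $\epsilon>0$. We
claim that for every~$z$:
\begin{itemize}
\item[(i)] the generator is represented in $\{S_z<\epsilon\}$;
\item[(ii)] a relative cycle in $\{S_z<t\}$ which is null-homologous in
$(\cE,\cE^-)$ bounds in $\{S_z<t+D+\epsilon\}$.
\end{itemize}
For a single function $\Phi=Q+f$, property (ii) follows from the
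inclusions
\[
\{\Phi<t\}\subset\{Q<t-\inf f\}\subset\{\Phi<t+D\},
\]
since the relative homology of a sublevel set of $Q$ injects into that
of the whole space. Perturb each $\Phi_i(z,\cdot)$ slightly to a Morse
function. Over a field, its filtered Morse complex splits into a single
generator, lying at the minimax level, and acyclic two-term complexes.
By the above, the two levels in each of the latter differ by less than
$D+\epsilon$. The Morse complex of the sum is the tensor product of
these complexes. One summand of it is a single generator, lying at the
sum of the minimax levels. Every other summand has a two-term tensor
factor, and hence a contracting homotopy that raises the level by less
than $D+\epsilon$. This proves (i) and (ii).

Triangulate $N$ so finely that $S_z$ varies by less than $\epsilon$,
uniformly on $\cE$, as $z$ ranges over the star of any vertex. Let
$\sigma^*$ be the cell dual to a simplex $\sigma$. By induction on
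$j=\dim\sigma$ we choose relative chains $c_\sigma$ in $\cE$, of degree
$\iota+j$, such that
\[
\partial c_\sigma=\sum_\tau[\sigma:\tau]\,c_\tau,\qquad
S\leq jD+O(\epsilon)\ \text{ on }\sigma^*\times c_\sigma.
\]
For vertices we take representatives of one fixed generator, using (i).
For $j\geq1$ the required boundary is a cycle. It is null-homologous:
for $j=1$ it is a difference of two representatives of the generator,
and for $j>1$ its degree exceeds $\iota$. So (ii) provides $c_\sigma$.

With the usual signs, $\sum_\sigma\pm\sigma^*\times c_\sigma$ is a
relative cycle. It meets the fiber over a vertex in the generator, so it
represents the product of $[N]$ and the generator. Now let
$\epsilon\to0$.
\end{proof}

\subsection{Two periodic potentials}

Given $\eta>0$, call a quadratic form on $\R^2$ \emph{admissible} if it
is
\[
B(s,s')=\lambda(s-s')^2+\epsilon s^2,\qquad
\tfrac14\leq\lambda\leq\tfrac34,\quad0<\epsilon\leq\eta.
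\]

\begin{prop}\label{prop-pot}
For every $d\geq2$ there are numbers $0<a<b<1$ and $0<\eta<1$, and
smooth $\Z^2$-periodic functions $V,V':\R^2\to[0,3]$, with the following
property. Let $B_1,B_2$ be admissible, let $w,v\in\R^2$ with
$|v|\leq\eta$, and define a function on $\R^2\times\R^2$ by
\begin{equation}\label{eq-Phi}
\Phi(\xi,\xi')=V(w+\xi)+V'(w+v+\xi')+B_1(\xi_1,\xi'_1)-B_2(\xi_2,\xi'_2).
\end{equation}
Then $\ell_p(\Phi)\leq a$ if $p\nmid d$, and $\ell_p(\Phi)\geq b$ if
$p\mid d$.
\end{prop}

The linear algebra behind the proof is that of the $d$-outcome version
of the Popescu--Rohrlich box \cite{PR}. A different way of making Floer
theory detect a prescribed prime, by means of Moore spaces in high
dimensions, appears in \cite{AS,LS}.

\begin{proof}
\emph{The construction.} Introduce symbols $e_i^s$, with $i\in\{0,1\}$
and $s\in\Z/d$. Call an ordered pair $(e_i^s,e_j^{s'})$ \emph{forbidden}
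if $s'\neq s+ij$. Assign distinct heights $h_r\in(1/3,2/3)$ to the
forbidden pairs $r$. Choose $0<\kappa<1/12$ so that these heights are at
least $4\kappa$ apart, and put
\[
\sigma=\kappa^2/4,\qquad\eta=\sigma/100,\qquad
a=\sigma+2\eta,\qquad b=2\sigma-2\eta.
\]

In the plane with coordinates $(u_1,u_2)$, embed a graph in the
rectangle $|u_1|<\eta$, $0\leq u_2\leq1$. It runs from $(0,0)$ to
$(0,1)$ and consists of five pieces in series: an arc, $d$ parallel
edges $e_0^s$ with common endpoints, an arc, $d$ parallel edges $e_1^s$
with common endpoints, and an arc. Place the two bundles of parallel
edges side by side, so that each $e_i^s$ crosses the band
$1/4\leq u_2\leq3/4$ once, going upwards along a vertical segment. The
middle arc returns downwards between the bundles. The translates of this
graph by $\{0\}\times\Z$ form a connected graph $\Gamma$.

Let $\mathcal N$ be a thin closed $\Z^2$-invariant regular neighborhood
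of $\Gamma+\Z^2$. For a forbidden pair $r=(e,e')$, let $\tau_r$ and
$\tau'_r$ be the short horizontal segments at height $h_r$ which cut
across $\mathcal N$ at $e$ and at $e'$, respectively. Choose a periodic
function $\chi_r$ with values in $[0,1]$ and equal to $1$ on $\tau_r$.
We require it to be supported within $\kappa$ of $\tau_r+\Z^2$, with
support meeting $\Gamma+\Z^2$ only in the translates of $e$. Choose
$\chi_r'$ in the same way for $\tau'_r$ and $e'$. Let
$V_0:\R^2\to[0,2]$ be periodic, equal to $0$ on $\Gamma$, and equal to
$2$ outside $\mathcal N$. Put
\[
V=V_0+\sigma\sum_r\chi_r,\qquad V'=V_0+\sigma\sum_r\chi'_r.
\]
By periodicity we may assume that $|w_1|\leq1/2$ and $0\leq w_2\leq1$.
We use the coordinates $u=w+\xi$ and $u'=w+v+\xi'$.

\smallskip
\emph{The case $p\nmid d$.} Let $z$ be the locally finite $1$-cycle on
$\Gamma$ with coefficient $1$ on the arcs and $1/d$ on the parallel
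edges. For each $i$ and $j$, the chain
\[
\sum_{s,s'}\Big(\frac{\delta_{s',s+ij}}{d}-\frac1{d^2}\Big)\,
e_i^s\times e_j^{s'}
\]
is a cycle, since its row sums and column sums vanish. Add these four
cycles to $z\times z$, together with all their translates under the
diagonal action of $\{0\}\times\Z$. We obtain a locally finite $2$-cycle
on $\Gamma\times\Gamma$ in which the forbidden squares and their
diagonal translates have coefficient zero. It projects properly and with
degree one to the $(\xi_2,\xi_2')$-plane, so it represents the
generator.

On $\Gamma\times\Gamma$ we have $|\xi_1|\leq1$ and
$|\xi_1-\xi'_1|\leq3\eta$, so $B_1\leq2\eta$. Also $V,V'\leq\sigma$ on
$\Gamma$. If $V(u)$ or $V'(u')$ vanishes, it follows that $\Phi\leq a$.
Otherwise $u_2$ is within $\kappa$ of some $h_r+l$, and $u'_2$ is within
$\kappa$ of some $h_{r'}+l'$, where $l,l'\in\Z$ and
$\chi_r(u)\chi'_{r'}(u')\neq0$. On the support of our cycle
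$(r,l)\neq(r',l')$, since equality would put $(u,u')$ in the interior of
a translate of a forbidden square. Hence $|u_2-u_2'|\geq2\kappa$, and
$B_2\geq\frac14(2\kappa-\eta)^2\geq\sigma$. So $\Phi\leq a$ on the whole
cycle.

\smallskip
\emph{The case $p\mid d$.} Put $\Sigma=\R\times[0,1]$ and
$Z=\{\Phi<b\}\cap(\Sigma\times\Sigma)$. On $\Sigma\times\Sigma$ we have
$B_1\geq0$ and $B_2\leq1$, so $\Phi\geq V+V'-1$. Thus
$Z\subset\mathcal N\times\mathcal N$, and $\cE^-$ is disjoint from
$\Sigma\times\Sigma$. If $u$ and $u'$ lie on horizontal integer
translates of $\tau_r$ and $\tau_r'$, then $B_2\leq2\eta$, and so
$\Phi\geq b$. Hence $Z$ contains no such pair.

We use \v Cech cohomology. Let $\varepsilon$ be the upward generator of
$H^1(\Sigma,\partial\Sigma)$. Let
$[e]\in H^1(\mathcal N\cap\Sigma,\mathcal N\cap\partial\Sigma)$ be dual
to the union of the horizontal integer translates of a cut across the
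edge $e$. This class does not depend on the height of the cut. The cuts
across one bundle separate the bottom of $\mathcal N\cap\Sigma$ from its
top, so
\[
\sum_s[e_i^s]=\varepsilon\qquad(i=0,1).
\]
For a forbidden pair $r=(e,e')$, the class $[e]\times[e']$ is supported
on the translates of $\tau_r\times\tau'_r$. It therefore restricts to
zero in $H^2(Z,Z\cap\partial(\Sigma\times\Sigma))$. In this group we
obtain
\[
[e_i^s]\times\varepsilon=[e_i^s]\times[e_j^{s+ij}]
=\varepsilon\times[e_j^{s+ij}]
\]
for all $i,j,s$. Applying this four times gives
\[
[e_0^s]\times\varepsilon=\varepsilon\times[e_0^s]
=[e_1^s]\times\varepsilon=\varepsilon\times[e_1^{s+1}]
=[e_0^{s+1}]\times\varepsilon.
\]
Summing over $s$, we get
$\varepsilon\times\varepsilon=d\,[e_0^0]\times\varepsilon=0$ on $Z$.

By excision, $\varepsilon\times\varepsilon$ defines a class in
$H^2(\R^4,\cE^-)$. It is non-zero on a large disc in the
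$(\xi_2,\xi'_2)$-plane, and we have shown that it restricts to zero on
$(\{\Phi<b\},\cE^-)$. So the generator is not represented in
$\{\Phi<b\}$.
\end{proof}

\section{Products of shears on a torus}\label{sec-torus}

In this section we turn Proposition~\ref{prop-pot} into inequalities
between Hamiltonians supported in a ball. The construction is in the
spirit of Viterbo's symplectic homogenization \cite{Vi-hom}, but does
not use its results.

{\sl Here the manifold is $\T=\R^{2n}/L\Z^{2n}$, with $n\geq2$,
coordinates $(x,y)$ and $\omega=dy\wedge dx$. The integer $L\geq 3$ is
chosen later.}

\subsection{Generating functions}

Let $(x,y)\mapsto(X,Y)$ be the time-one map of the lift to $\R^{2n}$ of
the flow of $H$. Let $S(x,Y,\xi)$ be a function on $\T\times\cE$ as in
Section~\ref{sec-minimax}. We call it a \emph{generating function} of
$[H]$ if two conditions hold. First, the equation $\partial_\xi S=0$ is
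regular, and its solutions parametrize the graph of the map by
\[
y-Y=\partial_xS,\qquad X-x=\partial_YS.
\]
Second, the critical values of $S$ are the actions of the corresponding
orbits.

\begin{prop}[\cite{MO,Mi}]\label{prop-gf}
If $S$ is a generating function of $\phi$, then
$c_p(\phi)=\ell_p([\T];S)$ and $c_p(\phi^{-1})=\ell_p([\T];-S)$.
\end{prop}

This is the equality of Floer-theoretic and generating function spectral
numbers in a cotangent bundle. It is applied to the graph of the lifted
map in $(\R^{2n}\times\R^{2n})/L\Z^{2n}\cong T^*\T$, where the lattice
acts diagonally. The Floer complex of this graph and the zero section is
the Hamiltonian Floer complex. The second formula follows from the first
by Poincar\'e duality on both sides. Orientation conventions play no
role: a discrepancy would twist one side by a local system of signs on
$\T$, and this system is trivial because both rational homologies are
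non-zero.

\subsection{The shears}

Fix $d$, and take $a,b,\eta,V,V'$ from Proposition~\ref{prop-pot}. Fix
$m$ so large that
\[
a':=ma+12n\ <\ b':=mb-12n.
\]
Write $\bar x=(x_1,x_2)$, $\bar y=(y_1,y_2)$ and
$I=\operatorname{diag}(-1,1)$. For an integer $k\geq2$ put $t_0=0$ and,
for $1\leq i\leq m$,
\[
t_{2i-1}=i-\tfrac1k,\quad t_{2i}=i,\qquad
W_{2i-1}(u)=\tfrac1kV(ku),\quad W_{2i}(u)=\tfrac1kV'(ku).
\]
The functions $G_j=W_j(\bar x+t_jI\bar y)$ are well defined on $\T$,
since $kt_j\in\Z$. Set
\[
\psi_k=[G_{2m}]\cdots[G_2][G_1].
\]
Let $U:\T\to[0,6]$ be a smooth function of $y$ alone. We take $U=0$ near
$y=0$, and $U=6$ wherever the distance from $y$ to $L\Z^n$ is at least
$\eta$.

\begin{lem}\label{lem-shear}
For all large $k$,
\[
\psi_k\leq_p[(a'+mU)/k]\ \text{ if }p\nmid d,\qquad
[(b'-mU)/k]\leq_p\psi_k\ \text{ if }p\mid d.
\]
\end{lem}

\begin{proof}
The flow of $G_j$ preserves $\bar x+t_jI\bar y$. Let $u_j$ be the value
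of this quantity during the $j$-th flow, and let $\bar y_j$ be the value
of $\bar y$ after that flow. With $u_0=\bar x$ and $\bar y_0=\bar y$, we
have
\begin{equation}\label{eq-rec}
u_j=u_{j-1}+(t_j-t_{j-1})I\bar y_{j-1},\qquad
\bar y_j=\bar y_{j-1}-\nabla W_j(u_j).
\end{equation}
The $j$-th flow changes $\bar x$ by $t_jI\nabla W_j(u_j)$. For
$\xi_1,\dots,\xi_{2m}\in\R^2$ and $\xi_0=0$, put
\[
S(x,Y,\xi)=\sum_{j=1}^{2m}W_j(\bar x+t_jI\bar Y+\xi_j)
-\sum_{j=1}^{2m}
\frac{\langle I(\xi_j-\xi_{j-1}),\xi_j-\xi_{j-1}\rangle}{2(t_j-t_{j-1})}.
\]
Substitute
\[
u_j=\bar x+t_jI\bar Y+\xi_j,\qquad
\bar y_{j-1}=\bar Y+\frac{I(\xi_j-\xi_{j-1})}{t_j-t_{j-1}},\qquad
\bar y_{2m}=\bar Y.
\]
Then the first equation in \eqref{eq-rec} holds identically, and the
second is $\partial_{\xi_j}S=0$. These equations are triangular, hence
regular. On their solutions
$\partial_{\bar x}S=\sum\nabla W_j=\bar y-\bar Y$ and
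$\partial_{\bar Y}S=\sum t_jI\nabla W_j=\bar X-\bar x$. At a critical
point, summation by parts identifies the second sum in $S$ with
$\oint(y-Y)\,dx$. So $S$ is a generating function of $\psi_k$. The same
computation shows that $S+F(Y)$ is a generating function of $[F]\psi_k$
for any function $F$ of $y$ alone.

Replace $\xi$ by $\xi/k$, and put $w_i=k(\bar x+t_{2i-1}I\bar Y)$. Then
\[
kS=\sum_{i=1}^m\big(V(w_i+\xi_{2i-1})+V'(w_i+I\bar Y+\xi_{2i})\big)
+A(\xi^{(1)})-A(\xi^{(2)}).
\]
Here $\xi^{(1)},\xi^{(2)}\in\R^{2m}$ collect the first and the second
coordinates of the $\xi_j$, and
\[
A(s)=\frac12\sum_{i=1}^m(s_{2i}-s_{2i-1})^2
+\frac1{2(k-1)}\sum_{i=1}^m(s_{2i-1}-s_{2i-2})^2,\qquad s_0=0.
\]
For large $k$ there are admissible forms $B^\pm$ such that
\[
\sum_iB^-(s_{2i-1},s_{2i})\leq A(s)\leq\sum_iB^+(s_{2i-1},s_{2i}).
\]
For $B^+$ take $\lambda=3/4$ and $\epsilon=\eta$. For $B^-$ take
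$\lambda=1/4$ and a small $\epsilon$ depending on $k$; this is possible
because $A-\frac14\sum(s_{2i}-s_{2i-1})^2$ is positive definite. It
follows that
\[
\sum_i\Phi_i^-\leq kS\leq\sum_i\Phi_i^+,
\]
where $\Phi_i^\pm$ is the function \eqref{eq-Phi} of
$(\xi_{2i-1},\xi_{2i})$ with $w=w_i$, $v=I\bar Y$, $B_1=B^\pm$ and
$B_2=B^\mp$. All three quadratic parts are positive definite in
$\xi^{(1)}$ and negative definite in $\xi^{(2)}$.

Proposition~\ref{prop-pot} and the trivial bound $0\leq\ell_p\leq6$
give, over every point of $\T$,
\[
\ell_p(\Phi_i^+)\leq a+U\ \text{ if }p\nmid d,\qquad
\ell_p(-\Phi_i^-)\leq-b+U\ \text{ if }p\mid d.
\]
Apply Lemma~\ref{lem-sum} with $D=6$ and $N=\T$. In the two cases we
obtain, respectively,
\[
\ell_p\big([\T];kS-m(a+U)\big)\leq12n,\qquad
\ell_p\big([\T];-kS+m(b-U)\big)\leq12n.
\]
Divide by $k$, and apply Proposition~\ref{prop-gf} to
$[-m(a+U)/k]\psi_k$ and to $[-m(b-U)/k]\psi_k$.
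\end{proof}

\subsection{Cutting off}

Generate $\psi_k$ by a Hamiltonian $G$ which runs through
$G_1,\dots,G_{2m}$ in turn. There is a constant $C$, independent of $k$
and $L$, such that $0\leq G\leq C/k$ and all trajectories of $G$ have
length at most $C$. Indeed, $t_j\leq m$ and $|\nabla W_j|$ is bounded
independently of $k$. Let $B(r)$ be the closed ball of radius $r$ about
the origin, and put $B=B(C+2)$. Fix $L>2(C+4)$, so that $B(C+4)$ embeds
in~$\T$.

\begin{prop}\label{prop-model}
There are a smooth function $h\geq0$ on $\T$ and Hamiltonians $H_k$ with
the following properties. The function $h$ vanishes near the origin and
equals a constant $h_\infty>b'$ outside $B(1)$. The $H_k$ are supported
in the interior of $B$, and $\max|H_k|\to0$. For all large $k$,
\begin{equation}\label{eq-model}
[H_k]\leq_p[(a'+h)/k]\ \text{ if }p\nmid d,\qquad
[(b'-h)/k]\leq_p[H_k]\ \text{ if }p\mid d.
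\end{equation}
\end{prop}

\begin{proof}
Put $H_k=\chi G$, where $\chi:\T\to[0,1]$ is supported in the interior
of $B$ and equals $1$ near $B(C+1)$. The element $[H_k]\psi_k^{-1}$ is
generated by
\[
\chi G_t-G_t\circ\varphi^t_G\circ(\varphi^t_{\chi G})^{-1}.
\]
This function is bounded in absolute value by $C/k$. It vanishes on
$B(1)$, because a trajectory of $G$ which ends there stays in $B(C+1)$.
Choose $h$ of the stated form, with $h\geq2mU$ and $h_\infty\geq2C$.
Then, for every $p$,
\[
[-h/2k]\,\psi_k\leq_p[H_k]\leq_p[h/2k]\,\psi_k.
\]
Now apply Lemma~\ref{lem-shear} and the inequality $mU\leq h/2$.
\end{proof}

\section{From the torus to $M$}\label{sec-local}

\subsection{Locality of small spectral numbers}

Our goal here is to transfer \eqref{eq-model} to $M$. Locality
statements of this kind are familiar; see \cite{BT} and the references
there.

\begin{lem}\label{lem-local}
Suppose that $B(r+2)$ is symplectically embedded both in $\T$ and in a
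strongly semi-positive manifold $M$. There is $\hbar>0$ with the
following property. Let $K$ be supported in the interior of $B(r)$, with
$\int_0^1\max|K_t|\,dt\leq\hbar$, and let $\lambda>0$. If
$c_p([K])\leq\lambda$ on $\T$, then $c_p([K])\leq\lambda$ on $M$.
\end{lem}

\begin{proof}
Fix compatible almost complex structures $J$ on the two manifolds, both
standard on $B(r+2)$. Choose $\hbar$ so that $10\hbar$ is less than
$\pi/4$ and less than the area of every non-constant $J$-sphere. We may
assume that $K$ is periodic in time, that $c_p([K])<\lambda$ on $\T$,
and that $\lambda\leq\hbar$. (For $\lambda>\hbar$ the conclusion follows
from Proposition~\ref{prop-spec}.) Put $B_*=B(r+1)$.

On both manifolds choose regular Floer and PSS data depending on
$\delta>0$, with Hamiltonians $K_\delta$. We require the data to agree
over $B(r+2)$, and to converge smoothly to those given by $(K,J)$ as
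$\delta\to0$. The PSS cycle $z$ of the unit counts planes $u(s,t)$ which
are holomorphic for $s\leq0$ and solve the Floer equation for $s\geq1$.
The action of the terminal orbit plus the energy of the plane is at most
$2\hbar$. Wherever the Floer equation holds, the action of $u(s,\cdot)$
is non-increasing in $s$.

\smallskip
\emph{Claim.} Let $\delta$ be small. Let $u$ be a PSS plane, or a Floer
trajectory starting at an orbit which lies, with its capping, in $B_*$.
Suppose that $u$ has energy at most $10\hbar$ and terminal action
greater than $\lambda$. Then $u$ lies in the interior of $B_*$.

\smallskip
Suppose that $u_\delta$, $\delta\to0$, are counterexamples. There is too
little energy for bubbling. So any sequence of $s$-translates of the
$u_\delta$ has a subsequence converging on compact sets to a solution
$u$ of the limiting equation. This limit is $J$-holomorphic outside
$B(r)$.

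We show that $u$ either lies in the interior of $B_*$ or is a constant
outside $B(r)$. If $u$ avoids $B(r)$, it extends to a sphere of small
area and is constant. Suppose instead that $u$ meets both $B(r)$ and a
point $q\in\partial B_*$. By unique continuation it is nowhere locally
constant outside $B(r)$. The orbits of $K$ outside $B(r)$ are constant.
So an end of $u$ which accumulates in the ball of radius $1/2$ about $q$
contains loops shrinking to a point. By monotonicity the end converges
to that point, and the singularity is removable. After filling in such
ends, $u$ is a proper holomorphic curve over this ball, passing through
its center. Its area is at least $\pi/4$, which is a contradiction.

In the PSS case the untranslated limit is not a constant outside $B(r)$,
because the action of $u_\delta(1,\cdot)$ exceeds $\lambda$. Hence, for
small $\delta$, $u_\delta$ maps the disc $\{s\leq1\}$ into the interior
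of $B_*$. In the Floer case the initial orbit has action greater than
$\lambda$, and so lies close to $B(r)$. In both cases there is a first
value $s_\delta$ for which the loop $u_\delta(s_\delta,\cdot)$ meets
$\partial B_*$. The limit of the translates by $s_\delta$ meets
$\partial B_*$, and is therefore constant. So these loops, which are
capped inside $B_*$, have actions tending to $0$. But their actions
exceed $\lambda$. This proves the claim.

\smallskip
On $\T$ there is a chain $w$, with coefficients in the prime field, such
that $z-\partial w$ has level less than $\lambda$. The level of
$\partial w$ is at most $2\hbar$. The boundary depth of a Floer complex
is at most the Hofer norm of the Hamiltonian \cite{U-depth}, so we may
choose $w$ of level at most $5\hbar$. Discard the terms of $w$ of action
at most $\lambda$. The level of $z-\partial w$ is still at most
$\lambda$. For small $\delta$ the remaining orbits of $w$ lie in $B_*$.
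We cap them in $B_*$ and regard $w$ as a chain on $M$ as well.

On either manifold, the terms of $z$ and of $\partial w$ of action
greater than $\lambda$ are counted by solutions of energy at most
$5\hbar$. By the claim these solutions lie in $B_*$. So they are the
same on the two manifolds, and carry the same signs. Thus $z-\partial w$
has level at most $\lambda$ on $M$ too. Let $\delta\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm-sep}}\label{sec-proof}

\subsection{An averaging lemma}

We use the Basic Lemma of A.~Katok \cite{Ka} in the following form. Let
$O,O'\subset M$ be open, with
$\operatorname{vol}O'\leq\operatorname{vol}O$, and let $\epsilon>0$.
Then there is $\theta\in\Ham(M,\omega)$ with
$\operatorname{vol}(O'\setminus\theta^{-1}(O))<\epsilon$.

\begin{lem}\label{lem-avg}
Let $f\in C^\infty(M)$ be positive somewhere, and let $Z\subset M$ be a
compact set of volume zero. There are
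$\theta_1,\dots,\theta_N\in\Ham(M,\omega)$ such that
$\sum_jf\circ\theta_j>2$ on $Z$.
\end{lem}

\begin{proof}
Let $f\geq c>0$ on a non-empty open set $O$, and let $O'$ be an open
neighborhood of $Z$ with
$\operatorname{vol}O'\leq\operatorname{vol}O$. Take finitely many
Hamiltonian vector fields which span every tangent space. Composing
their flows gives a family $\theta_v$, with $v$ in a small closed cube,
such that $\theta_v(Z)\subset O'$ and $v\mapsto\theta_v(q)$ is a
submersion for each $q\in M$. The push-forward of the normalized
Lebesgue measure under this submersion is at most $C_0$ times the
volume, with $C_0$ independent of $q$. For $\theta$ given by Katok's
lemma and for $q\in Z$, we get
\[
\int f(\theta\theta_v(q))\,dv\geq
c\,(1-C_0\epsilon)-C_0\epsilon\max|f|.
\]
This is positive for small $\epsilon$. Riemann sums with equal weights
approximate the integral uniformly in $q$. It remains to multiply a
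sufficiently fine Riemann sum by its number of terms.
\end{proof}

\subsection{Completion of the proof}

Multiplying $\omega$ and all Hamiltonians by a positive constant
multiplies spectral numbers by that constant. Since $\phi$ may be
replaced by a power, the theorem is unaffected. We may therefore assume
that $M$ contains the ball $B(C+4)$ of Section~\ref{sec-torus}. Extend
$H_k$ to $M$ by zero, and $h$ by $h_\infty$.

The two inequalities \eqref{eq-model} say that
\[
c_p\big([H_k][(h_\infty-h)/k]\big)\leq\frac{h_\infty+a'}k,\qquad
c_p\big([(h_\infty-h)/k][H_k]^{-1}\big)\leq\frac{h_\infty-b'}k.
\]
The right-hand sides are positive. The elements on the left are
generated by Hamiltonians of size $O(1/k)$ supported in the interior of
$B$. By Lemma~\ref{lem-local}, \eqref{eq-model} holds on $M$ for all
large $k$.

Let $\cS$ be the set of those $\psi\in\hG$ for which there is
$\beta\in\hG$ with
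\[
\beta\leq_p[0]\ \text{ for all }p\nmid d,\qquad
\psi\leq_p\beta\ \text{ for all }p\mid d.
\]
This set is closed under products and under conjugation. If $\psi\in\cS$
and $\psi'\leq_p\psi$ for all $p$, then $\psi'\in\cS$. We shall show
that the constant $[2]$ belongs to~$\cS$.

Put $f=b'-a'-2h$. This function is positive near the center of the ball.
Taking $\beta=[H_k][(a'+h)/k]^{-1}$ in the definition, we see from
\eqref{eq-model} that $[f/k]\in\cS$ for all large $k$.

Triangulate $M$ so finely that every simplex is displaceable, and let
$Z$ be the skeleton of codimension one. Lemma~\ref{lem-avg} gives a
function $g=\sum_jf\circ\theta_j$ with $g>2$ on $Z$. Each
$[f\circ\theta_j/k]$ is conjugate to $[f/k]$, so the product of these
$N$ elements lies in $\cS$. The flows of the factors move points by
$O(1/k)$. Hence the product is generated by a Hamiltonian of the form
$(g+O(1/k))/k$, which exceeds $(g-1)/k$ when $k$ is large. So
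$[(g-1)/k]\in\cS$. Taking powers,
\[
[\,l(g-1)\,]\in\cS\qquad\text{for all integers }l\geq1.
\]

Since $g>2$ near $Z$, there is a smooth function $F\geq0$, supported in
$M\setminus Z$, with $g-1\geq1-F$. It is a finite sum of functions with
disjoint displaceable supports. By Proposition~\ref{prop-spec}, parts 3)
and 4), we have $c_p([lF])\leq C_1$, with $C_1$ independent of $l$ and
$p$. Therefore
\[
[\,l-C_1]\leq_p[\,l-lF]\leq_p[\,l(g-1)]
\]
for all $p$. Choosing $l\geq C_1+2$, we conclude that $[2]\in\cS$.

Thus there is $\beta\in\hG$ with $c_p(\beta)\leq0$ for all $p\nmid d$
and $c_p(\beta^{-1})\leq-2$ for all $p\mid d$. The element
$\phi=[-1]\beta$ has the required properties. \qed

\end{document}
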